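\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Backward uniqueness for parabolic inequalities in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A classical theorem states that a nonzero solution of $\|\partial_tu-\Delta u\|_{2}\leq L\|u\|_{2}$ cannot vanish in finite time. We determine when the same is true in $L^p(\R^d)$, $1\leq p\leq\infty$: it is true if and only if $d|\frac1p-\frac12|\leq\frac32$. This condition also characterizes the injectivity of all Lipschitz perturbations of the heat flow. If the gradient is allowed on the right-hand side, then the exact range in the plane is $\frac43\leq p\leq4$.

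The positive results follow from a backward uniqueness theorem for arbitrary Banach spaces, in which self-adjointness is replaced by a resolvent bound. The counterexamples are smooth, real-valued and compactly supported. We also obtain optimal lower bounds for the decay of solutions at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Whether two different solutions of a parabolic equation can meet after a finite time is a basic question in the theory of dissipative systems. For an equation $u'+Au=F(u)$ on a Banach space $X$, with $F$ Lipschitz from a space $Y\subseteq X$ to $X$, the difference of two solutions satisfies
\begin{equation}\label{eq:abstract}
\|u'(t)+Au(t)\|_X\leq L\|u(t)\|_Y.
\end{equation}
One says that \emph{backward uniqueness} holds for \eqref{eq:abstract} if, for all $L,T>0$, every solution on $[0,T]$ with $u(T)=0$ vanishes identically.

For self-adjoint operators on a Hilbert space, backward uniqueness was established in the 1960s by Lions and Malgrange \cite{LM}, Lees and Protter \cite{LP}, and Agmon and Nirenberg \cite{AN63,AN67}. There $Y$ may be the form domain of $A$. If $Y=X$, then nonzero solutions cannot decay faster than $e^{-Ct^2}$ (see \cite{CL,AN67}), and this rate is attained \cite{Meshkov}. For later developments see \cite{BT,Ghidaglia,Kukavica,KX}. These results rest on logarithmic convexity or on Carleman estimates, both of which are derived from the inner product.

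Semilinear equations are often posed in $L^p$ or in spaces of continuous functions, because the nonlinearity need not be Lipschitz on $L^2$ (see \cite{Henry,Lunardi}). Here much less is known. If $L=0$, then backward uniqueness follows from analyticity of the semigroup; see \cite{Chorfi} for quantitative versions. For $L>0$, the convexity theorems for Banach spaces in \cite{AN63} assume that a multiple of $A$ generates a bounded group. This excludes the Laplacian on $L^p(\R^d)$ for every $p\neq2$, since $e^{it\Delta}$ is then unbounded \cite{Hormander}. To our knowledge, the question of backward uniqueness has remained open even for the model inequality
\begin{equation}\label{eq:heat}
\|\partial_tu(t)-\Delta u(t)\|_{p}\leq L\|u(t)\|_{p}.
\end{equation}

We answer this question for all $p$ and $d$. Write $X_p=L^p(\R^d)$ for $p<\infty$, and let $X_\infty$ be the space of bounded uniformly continuous functions on $\R^d$.

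\begin{theorem}\label{thm:main}
Let $d\geq1$ and $p\in[1,\infty]$. The following are equivalent:
\begin{enumerate}[$(1)$]
\item $d\,|\frac1p-\frac12|\leq\frac32$;
\item backward uniqueness holds for \eqref{eq:heat} in $X_p$;
\item for each Lipschitz map $F:X_p\to X_p$ and each $T>0$, the time-$T$ map of the equation $\partial_tu=\Delta u+F(u)$ is injective.
\end{enumerate}
If $(1)$ fails, then there are a Lipschitz map $G:[0,\infty)\to X_p$ with $G(0)=0$ and a real-valued $u\in C^\infty_c([0,\infty)\times\R^d)$ with $u(0)\neq0$ such that
\begin{equation}\label{eq:G}
\partial_tu(t)=\Delta u(t)+G(\|u(t)\|_p)\qquad(t\geq0).
\end{equation}
\end{theorem}

Thus backward uniqueness holds for all $p$ if $d\leq3$, and for $d\geq4$ it holds exactly when $\frac{2d}{d+3}\leq p\leq\frac{2d}{d-3}$. The counterexample can be supported in an arbitrarily small ball, so it applies on every domain, with Dirichlet or Neumann conditions.

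Once derivatives are allowed on the right-hand side, failure occurs already in dimensions two and three. Let $H^{s,p}$ be the Bessel potential space on $\R^d$ and consider
\begin{equation}\label{eq:heats}
\|\partial_tu(t)-\Delta u(t)\|_{p}\leq L\|u(t)\|_{H^{s,p}}.
\end{equation}

\begin{theorem}\label{thm:gradient}
Let $p\in(1,\infty)$ and $s\in[0,1]$. If backward uniqueness holds for \eqref{eq:heats}, then
\begin{equation}\label{eq:condition}
d\,\big|\tfrac1p-\tfrac12\big|+s\leq\tfrac32.
\end{equation}
The converse is true if $d\leq2$ or $s\leq\frac{d+3}{2d+2}$. In particular, for $d=2$ and $s=1$ backward uniqueness holds if and only if $\frac43\leq p\leq4$.
\end{theorem}

We do not settle the converse for the remaining values of $s$ when $d\geq3$; see Problem \ref{prob}.

The positive statements come from Theorem \ref{thm:abstract}, which makes no assumption on the geometry of $X$. For $Y=X$ it yields backward uniqueness whenever $-A$ generates an analytic semigroup, $A$ has real spectrum, and
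\[
\|(A-z)^{-1}\|\leq C\frac{|z|}{|\Imag z|^2}\qquad(z\in\C\setminus\R,\ |z|\geq1).
\]
This rate of growth is optimal on the scale of powers (Remark \ref{rem:sharp}). The theorem also applies to elliptic operators with measurable coefficients on arbitrary domains (Example \ref{ex:gaussian}), and it gives lower bounds for solutions. For instance, for \eqref{eq:heat} with $p=\infty$ the fastest possible decay is $\exp(-Ct^4)$ if $d=2$ and $\exp(-e^{Ct})$ if $d=3$ (Theorem \ref{thm:decay}).

Several known ideas enter the proofs. The use of the Laplace transform and of resolvent bounds goes back to \cite{AN63}. Low frequencies in time are handled by passing from $L^1$ to $L^\infty$, which needs no smoothness of the symbol; this is the simplest case of the off-diagonal multiplier estimates in \cite{RV}. We then follow the point at which $e^{\lambda t}\|u(t)\|_Y$ is largest as $\lambda$ increases, a one-dimensional relative of Wolff's method \cite{Wolff}. The resolvent bounds for $\Delta$ are known consequences of Bochner--Riesz theory \cite{Fefferman,Cordoba,KL}. Counterexamples obtained by gluing modes of increasing frequency are familiar from \cite{Plis,Miller,Meshkov}. Our modes are spherical waves, which we switch on and off by a finite series of Tychonoff type \cite{Tychonoff}. The point is that the resulting error and the wave itself carry their $L^p$-norms at different spatial scales.

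Section \ref{sec:prelim} fixes the setting and collects the resolvent estimates. The abstract theorem is proved in Section \ref{sec:positive}, and the counterexamples are constructed in Section \ref{sec:converse}. Section \ref{sec:heat} contains the proofs of Theorems \ref{thm:main} and \ref{thm:gradient} and the decay rates.

\subsection{Notation and terminology}

Banach spaces are complex, and $\La(X,Y)$ is the space of bounded operators from $X$ to $Y$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the variable parameters, and $a\eqsim b$ if $a\lesssim b\lesssim a$. Fourier multipliers on $\R^d$ are normalized so that $-\Delta$ has symbol $|\xi|^2$. We put $H^{0,p}:=X_p$ for all $p\in[1,\infty]$, and
\[
\delta(p):=d\,\big|\tfrac1p-\tfrac12\big|-\tfrac12.
\]
Condition \eqref{eq:condition} then reads $\delta(p)+s\leq1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mild solutions}\label{sec:mild}

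Throughout, $-A$ generates an analytic $C_0$-semigroup on $X$, and $Y$ is a Banach space with $D(A)\hookrightarrow Y\hookrightarrow X$ such that
\begin{equation}\label{eq:interpolation}
\|x\|_Y\lesssim\|x\|_X^{1-\alpha}(\|x\|_X+\|Ax\|_X)^\alpha\qquad(x\in D(A))
\end{equation}
for some $\alpha\in[0,1)$. For $A=-\Delta$ on $X_p$ and $Y=H^{s,p}$ one can take $\alpha=s/2$.

Let $J=[0,T]$ or $J=[0,\infty)$. A \emph{solution} of \eqref{eq:abstract} on $J$ is a function $u\in C(J;Y)$ such that
\begin{equation}\label{eq:mild}
u(t)=e^{-tA}u(0)+\int_0^te^{-(t-r)A}f(r)\,dr\qquad(t\in J)
\end{equation}
for a strongly measurable $f$ with $\|f(t)\|_X\leq L\|u(t)\|_Y$ almost everywhere. Classical solutions are included. If $\eta$ is a scalar Lipschitz function then, by Fubini's theorem, $\eta u$ satisfies \eqref{eq:mild} with $f$ replaced by $\eta f+\eta'u$.

For $h\in L^\infty(\R;X)$ with compact support, the equation $v'+Av=h$ on $\R$ will mean that $v(t)=\int_{-\infty}^te^{-(t-r)A}h(r)\,dr$ for all $t$. By \eqref{eq:interpolation}, $\|e^{-tA}\|_{\La(X,Y)}\lesssim t^{-\alpha}$ on bounded intervals, and hence $v\in C(\R;Y)$. See \cite{Lunardi} for this background.

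\subsection{Resolvent growth}

Let $N:[1,\infty)\to[1,\infty)$ be nondecreasing, with $N(2R)\leq2^kN(R)$ for some integer $k\geq0$ and all $R$. Then $N(bR)\leq(2b)^kN(R)$ for $b\geq1$. We say that $A$ has \emph{resolvent growth $N$} if $\sigma(A)\subseteq\R$ and
\[
\|(A-z)^{-1}\|_{\La(X,X)}\leq\frac1{|\Imag z|}N\Big(\frac{|z|}{|\Imag z|}\Big)\qquad(z\in\C\setminus\R,\ |z|\geq1).
\]
Since $A(A-z)^{-1}=I+z(A-z)^{-1}$, it follows from \eqref{eq:interpolation} that for the same $z$,
\begin{equation}\label{eq:resolventY}
\|(A-z)^{-1}\|_{\La(X,Y)}\lesssim\frac{|z|^\alpha}{|\Imag z|}N\Big(\frac{|z|}{|\Imag z|}\Big).
\end{equation}

\subsection{The Laplacian}

For $R\geq2$ and $g\in C^\infty(\R)$ supported in $[-1,1]$, let $T_{g,R}$ be the Fourier multiplier with symbol $g(R(|\xi|^2-1))$. The following bounds are classical. We include Fefferman's argument \cite{Fefferman} for the first one, because the endpoint of Theorem \ref{thm:main} allows no loss in the exponent.

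\begin{lemma}\label{lem:annulus}
The following estimates hold uniformly for $g$ in bounded subsets of $C^\infty$.
\begin{enumerate}[$(1)$]
\item If $|\frac1p-\frac12|\geq\frac1{d+1}$, then $\|T_{g,R}\|_{p\to p}\lesssim R^{\delta(p)}$.
\item If $d=2$ and $\frac43\leq p\leq4$, then $\|T_{g,R}\|_{p\to p}\lesssim(\log R)^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By duality we may assume that $1\leq p\leq\frac{2d+2}{d+3}$. For such $p$ the Tomas--Stein theorem \cite[Chapter IX]{Stein} states that $\|\mathcal Ff\|_{L^2(S^{d-1})}\lesssim\|f\|_p$, where $\mathcal F$ is the Fourier transform. For $d=1$ this is trivial. Integrating over the radius, we obtain
\[
\|\mathcal Ff\|_{L^2(\{||\xi|^2-1|\leq1/R\})}\lesssim R^{-1/2}\|f\|_p.
\]
Let $Q_l:=Rl+[0,R)^d$ for $l\in\Z^d$, and let $f$ be supported in $Q_0$. We apply the last estimate to the functions $x^\gamma f$. Leibniz's rule then gives $\|\partial^\gamma\mathcal F(T_{g,R}f)\|_2\lesssim R^{|\gamma|-1/2}\|f\|_p$ for $|\gamma|\leq d+1$. By Plancherel's theorem,
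\[
\|(1+|x|/R)^{d+1}T_{g,R}f\|_2\lesssim R^{-1/2}\|f\|_p,
\]
and H\"older's inequality yields $\|T_{g,R}f\|_{L^p(Q_l)}\lesssim R^{\delta(p)}(1+|l|)^{-d-1}\|f\|_p$. The estimate for general $f$ follows from translation invariance and Young's inequality on $\Z^d$.

(2) C\'ordoba's theorem \cite{Cordoba} states that, for smooth $\psi$ supported in $[-1,1]$, the multiplier $\psi(R(|\xi|-1))$ has norm at most $C(\log R)^{1/4}$ on $L^4(\R^2)$, where $C$ depends on bounds for finitely many derivatives of $\psi$. Apply this with $\psi(\sigma)=g(2\sigma+\sigma^2/R)$ for $|\sigma|\leq1$, and use duality and interpolation.
\end{proof}

\begin{proposition}\label{prop:laplacian}
The operator $-\Delta$ on $X_p$ has resolvent growth $N$, for a suitable constant $C$, in each of the following cases:
\begin{enumerate}[$(1)$]
\item $d\geq1$, $p\in[1,\infty]$ and $N(R)=CR^\kappa$ with $\kappa=\max\big(\delta(p),\frac{d-1}{2d+2}\big)$;
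\item $d=2$, $p\in[\frac43,4]$ and $N(R)=C(1+\log R)^{1/4}$;
\item $d=2$, $p\in(1,\infty)\setminus[\frac43,4]$ and $N(R)=CR^{\delta(p)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (3) is contained in \cite[Theorem 1.4]{KL}. In (1), the equality $\delta(p)=\frac{d-1}{2d+2}$ holds when $|\frac1p-\frac12|=\frac1{d+1}$. By interpolation, it therefore suffices to prove (1) and (2) for the exponents in Lemma \ref{lem:annulus}.

The heat semigroup is bounded analytic of angle $\frac\pi2$, so the resolvent is $O(1/|z|)$ outside each sector around $(0,\infty)$. By scaling it remains to consider $z=1\pm i/R$ with $R\geq2$. Let $\chi$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $R_j:=2^{-j}R$ and choose $j_0\geq0$ with $R_{j_0}\in[2,4)$. With $\sigma=|\xi|^2-1$ we have
\[
\frac1{|\xi|^2-z}=\sum_{j=0}^{j_0}R_jg_j(R_j\sigma)+\frac{1-\chi(R_{j_0}\sigma)}{\sigma\mp i/R},
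\]
where $g_0(y)=\chi(y)/(y\mp i)$ and $g_j(y)=(\chi(y)-\chi(2y))/(y\mp i2^{-j})$ for $j\geq1$. The $g_j$ form a bounded subset of $C^\infty$. The derivatives of order $l$ of the last term are $O((1+|\xi|)^{-2-l})$ uniformly in $R$, so its kernel is bounded in $L^1$. By Lemma \ref{lem:annulus}, the norm of the resolvent is at most a constant times $1+\sum_jR_jN(R_j)\lesssim RN(R)$.
\end{proof}

\section{Backward uniqueness results}\label{sec:positive}

In this section $A$, $X$, $Y$ and $\alpha$ are as in Subsection \ref{sec:mild}, and $A$ has resolvent growth $N$.

\subsection{A weighted inequality}

The next estimate replaces the Carleman inequality of the Hilbert space theory. The weight on its right-hand side has a corner at the point $t$.

\begin{proposition}\label{prop:weighted}
There is a constant $C_0$ with the following property. Let $h\in L^\infty(\R;X)$ and $v$ both have compact support, with $v'+Av=h$. Then for all $\lambda\geq2$, $\mu\in(0,\lambda]$ and $t\in\R$,
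\[
e^{\lambda t}\|v(t)\|_Y\leq C_0\frac{\lambda^\alpha}{\mu}N\Big(\frac\lambda\mu\Big)\operatorname*{ess\,sup}_{r\in\R}e^{\lambda r+\mu|r-t|}\|h(r)\|_X.
\]
\end{proposition}

\begin{proof}
By translation we may take $t=0$. Let $S$ be the essential supremum, and put $R:=\lambda/\mu$ and $B:=\lambda^\alpha\mu^{-1}N(R)$. The transforms $\wh v(z):=\int_\R e^{zr}v(r)\,dr$ and $\wh h(z)$ are entire, with values in $Y$ and $X$ respectively. If $\Real z$ is sufficiently negative, then Fubini's theorem gives
\begin{equation}\label{eq:laplace}
\wh v(z)=(A-z)^{-1}\wh h(z).
\end{equation}
By analytic continuation this holds on $\C\setminus\R$.

Let $\psi$ be smooth, supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. Put $\nu_j:=2^j\mu$, $\psi_0(y):=\psi(y/\mu)$ and $\psi_j(y):=\psi(y/\nu_j)-\psi(2y/\nu_j)$ for $j\geq1$. Since $r\mapsto e^{\lambda r}v(r)$ is continuous in $Y$, Fourier inversion shows that
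\[
2\pi v(0)=\sum_{j\geq0}v_j,\qquad v_j:=\int_\R\psi_j(y)\wh v(\lambda+iy)\,dy,
\]
with convergence in $Y$. As $\alpha<1$, it suffices to prove that $\|v_j\|_Y\lesssim2^{-j(1-\alpha)}BS$.

First let $j=0$. For $|\Real z-\lambda|\leq\mu/2$ we have $\|\wh h(z)\|_X\leq4S/\mu$. On the circle $z=\lambda+\frac\mu2e^{i\vartheta}$ we have $1\leq|z|\leq2\lambda$ and $|\Imag z|=\frac\mu2|\sin\vartheta|$. Hence \eqref{eq:resolventY} and \eqref{eq:laplace} give
\[
\|\wh v(z)\|_Y\lesssim BS\mu^{-1}|\sin\vartheta|^{-k-1}.
\]
The polynomial $q(z):=(1-4\mu^{-2}(z-\lambda)^2)^{k+1}$ has modulus $|2\sin\vartheta|^{k+1}$ on this circle, and $q(\lambda+iy)\geq1$ for $y\in\R$. The maximum principle, applied to $q\wh v$, yields $\|\wh v(\lambda+iy)\|_Y\lesssim BS/\mu$ for $|y|\leq\mu/2$. Thus $\|v_0\|_Y\lesssim BS$.

Now let $j\geq1$ and $m_j(y):=\psi_j(y)(A-\lambda-iy)^{-1}$. On the support of $\psi_j$ one has $\nu_j/8\leq|y|\leq\nu_j/2$. For such $y$ and $|z-\lambda-iy|\leq|y|/2$,
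\[
1\leq|z|\leq\lambda+\nu_j\leq2^{j+1}\lambda,\qquad|\Imag z|\geq\nu_j/16,\qquad|z|/|\Imag z|\leq32R.
\]
By \eqref{eq:resolventY} and Cauchy's estimates, $\|m_j^{(l)}(y)\|_{\La(X,Y)}\lesssim\nu_j^{-l}2^{-j(1-\alpha)}B$ for $l=0,1,2$. Integration by parts shows that $K_j(r):=\int_\R e^{iyr}m_j(y)\,dy$ satisfies
\[
\|K_j(r)\|_{\La(X,Y)}\lesssim2^{-j(1-\alpha)}B\,\nu_j(1+\nu_j|r|)^{-2}.
\]
By \eqref{eq:laplace} we have $v_j=\int_\R K_j(r)e^{\lambda r}h(r)\,dr$, and the required bound follows.
\end{proof}

\subsection{Lower bounds under resolvent assumptions}

\begin{theorem}\label{thm:abstract}
Let $b_n:=(n^\alpha N(n))^{1/(1-\alpha)}$ for $n\geq1$, and suppose that
\begin{equation}\label{eq:osgood}
\sum_{n=1}^\infty\frac1{b_n}=\infty.
\end{equation}
Then backward uniqueness holds for \eqref{eq:abstract}. More precisely, let $u$ be a solution on $J$, and let $t_0\in J$ satisfy $t_0>0$ and $u(t_0)\neq0$. Then there is a $D\geq1$ such that
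\begin{equation}\label{eq:lower}
\|u(T)\|_X\geq\|u(t_0)\|_Y\exp\big(-4Dmb_m(T+1)\big)
\end{equation}
whenever $t_0\leq T\in J$ and $\sum_{n=1}^mb_n^{-1}>D(T+1)$.
\end{theorem}

\begin{proof}
By \eqref{eq:osgood} and the continuity of $u$, the second statement implies the first.

\emph{Step 1: localization.} Fix $T$, and for $t\geq T$ replace $u(t)$ by $e^{-(t-T)A}u(T)$. Let $\eta(t):=\max(0,\min(1,t/t_0,T+1-t))$ and $v:=\eta u$, extended by zero to $t<0$. Then $v$ is supported in $[0,T+1]$, $v(t_0)=u(t_0)$, and $v'+Av=h$ with
\begin{equation}\label{eq:h}
\|h(r)\|_X\leq L\|v(r)\|_Y+C_1\|u(t_0)\|_Y\mathbf 1_{[0,t_0]}(r)+C_2\|u(T)\|_X\mathbf 1_{[T,T+1]}(r).
\end{equation}
Here $C_1:=\max_{[0,t_0]}\|u\|_X/(t_0\|u(t_0)\|_Y)$ and $C_2:=\sup_{0\leq t\leq1}\|e^{-tA}\|$ do not depend on $T$.

\emph{Step 2: choice of the weight.} Put $\mu_n:=Db_n$ and $\lambda_n:=2n\mu_n$. Then
\begin{equation}\label{eq:small}
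C_0\frac{\lambda_n^\alpha}{\mu_n}N\Big(\frac{\lambda_n}{\mu_n}\Big)\leq C_02^{\alpha+k}D^{\alpha-1}=:\varepsilon.
\end{equation}
Fix $D\geq1$, independently of $T$, so large that $\varepsilon e(L+C_1)\leq\frac12$ and $\varepsilon C_2\leq\frac12$.

For each $\lambda>0$ choose a point $\tau(\lambda)\in[0,T+1]$ where $e^{\lambda r}\|v(r)\|_Y$ attains its maximum. Multiplying the inequalities that express maximality for $\lambda$ and for $\lambda'$, we find $(\lambda'-\lambda)(\tau(\lambda')-\tau(\lambda))\geq0$. So $\tau$ is nondecreasing. Since $\mu_n$ is nondecreasing, the intervals $[\lambda_n-\mu_n,\lambda_n+\mu_n]$ have disjoint interiors. Therefore
\[
\sum_{n=1}^m\big(\tau(\lambda_n+\mu_n)-\tau(\lambda_n-\mu_n)\big)\leq T+1<\sum_{n=1}^m\frac1{\mu_n}.
\]
Hence there is an $n\leq m$ such that $\lambda:=\lambda_n$ and $\mu:=\mu_n$ satisfy
\[
\tau(\lambda+\mu)-\tau(\lambda-\mu)\leq1/\mu.
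\]
Write $t:=\tau(\lambda)$, $t_\pm:=\tau(\lambda\pm\mu)$ and $E:=e^{\lambda t}\|v(t)\|_Y$. For every $r\in\R$,
\[
e^{(\lambda\pm\mu)r}\|v(r)\|_Y\leq e^{(\lambda\pm\mu)t_\pm}\|v(t_\pm)\|_Y\leq e^{\pm\mu t_\pm}E.
\]
As $|t_\pm-t|\leq1/\mu$, we conclude that
\begin{equation}\label{eq:corner}
e^{\lambda r+\mu|r-t|}\|v(r)\|_Y\leq eE\qquad(r\in\R).
\end{equation}

\emph{Step 3: absorption.} The weight $e^{\lambda r+\mu|r-t|}$ is increasing in $r$. By \eqref{eq:corner} at $r=t_0$, it is therefore at most $eE/\|u(t_0)\|_Y$ on $[0,t_0]$. On $[T,T+1]$ it is at most $e^{2\lambda(T+1)}$. Proposition \ref{prop:weighted} and \eqref{eq:h}--\eqref{eq:corner} now give
\[
E\leq\varepsilon\big(e(L+C_1)E+C_2e^{2\lambda(T+1)}\|u(T)\|_X\big)\leq\tfrac12E+\tfrac12e^{2\lambda(T+1)}\|u(T)\|_X.
\]
Since $E\geq\|u(t_0)\|_Y$ and $\lambda\leq2Dmb_m$, this proves \eqref{eq:lower}.
\end{proof}

\begin{corollary}\label{cor:power}
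Suppose that $N(R)=CR^\kappa$ with $\kappa\geq0$ and $\kappa+2\alpha\leq1$. Then backward uniqueness holds for \eqref{eq:abstract}. For each solution on $[0,\infty)$ with $u(0)\neq0$ there is a constant $C_u$ such that, for $t\geq1$,
\[
\|u(t)\|_X\geq
\begin{cases}
\exp\big(-C_ut^{\frac{2-2\alpha}{1-2\alpha-\kappa}}\big)&\text{if }\kappa+2\alpha<1,\\
\exp(-e^{C_ut})&\text{if }\kappa+2\alpha=1.
\end{cases}
\]
\end{corollary}

\begin{proof}
Here $b_n\eqsim n^\beta$ with $\beta=\frac{\alpha+\kappa}{1-\alpha}\leq1$. Apply \eqref{eq:lower} with $t_0\leq1$. If $\beta<1$, one can take $m\lesssim T^{1/(1-\beta)}$, so that $mb_mT\lesssim T^{2/(1-\beta)}$. If $\beta=1$, one can take $\log m\lesssim T$.
\end{proof}

For a nonnegative self-adjoint operator on a Hilbert space one has $\kappa=0$. The corollary then recovers the classical range $\alpha\leq\frac12$, and for $\alpha=0$ the classical bound $e^{-Ct^2}$.

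\begin{example}\label{ex:gaussian}
Let $\Omega\subseteq\R^d$ be open and let $A=-\operatorname{div}(a\nabla)$ with Dirichlet conditions, where $a$ is real, symmetric, bounded, measurable and uniformly elliptic. Let $p\in(1,\infty)$. The Gaussian upper bound for the heat kernel implies that
\[
\|e^{-wA}\|_{p\to p}\lesssim(|w|/\Real w)^\kappa\qquad(\Real w>0)
\]
for each $\kappa>d|\frac1p-\frac12|$; see \cite{CCO} and \cite[Chapter 7]{Ouhabaz}. For $\arg z=\vartheta\in(0,\pi)$, integrating $e^{wz}e^{-wA}$ along the ray $\arg w=\frac{\pi-\vartheta}2$ gives
\[
\|(A-z)^{-1}\|_{p\to p}\lesssim|z|^{-1}(\sin\tfrac\vartheta2)^{-1-\kappa}.
\]
The lower half-plane is symmetric, so $A$ has resolvent growth $CR^\kappa$. Hence backward uniqueness holds with $X=Y=L^p(\Omega)$ if $d|\frac1p-\frac12|<1$. This covers all $p\in(1,\infty)$ for $d\leq2$, and $\frac65<p<6$ for $d=3$.
\end{example}

\section{Converse results}\label{sec:converse}

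In this section $p\in[1,\infty]$ and $\delta:=\delta(p)>0$, so that $d\geq2$. We fix a number $\kappa$ with
\begin{equation}\label{eq:kappa}
0<\kappa\leq\delta\quad\text{if }p>2,\qquad0<\kappa<\delta\quad\text{if }p<2.
\end{equation}

\subsection{Spherical waves with compact support}

Let $P:=\partial_t-\Delta-1$. If a solution of $PV=0$ is simply cut off at scale $R$, the relative error has size $R^{-1}$. The next lemma gains a further factor $R^{-\kappa}$.

\begin{lemma}\label{lem:block}
For each sufficiently large $R$ there is a real-valued $V_R\in C^\infty(\R\times\R^d)$, supported in $\{|t|\leq2R,\ |x|\leq4R\}$, such that the following hold with constants independent of $R$ and $t$:
\begin{enumerate}[\rm(a)]
\item $\|V_R(t)\|_p\gtrsim1$ and $\|\nabla V_R(t)\|_p\gtrsim1$ if $|t|\leq R$;
\item $\|\partial^\gamma_{t,x}V_R(t)\|_p+\|\partial^\gamma_{t,x}V_R(t)\|_\infty\leq C_\gamma$ for each multi-index $\gamma$;
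\item $\|\partial_tV_R(t)\|_p\lesssim R^{-1/2}$;
\item $\|PV_R(t)\|_p+\|\partial_tPV_R(t)\|_p\lesssim R^{-1-\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find a complex-valued $V$ with properties (a)--(d) that is supported in $\{|t|\leq2R,\ |x|\leq R\}$. Indeed, we can then take $V_R(t,x):=\Real V(t,x)+\Imag V(t,x-3R\mathbf e_1)$, where $\mathbf e_1$ is the first unit vector; the two terms have disjoint supports.

Fix a smooth $\theta$ on $\R$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Fix a smooth $\zeta$ on $\R^d$, supported in $\{|x|\leq1\}$ and equal to $1$ for $|x|\leq\frac12$. Given $\omega\in[0,1]$ and smooth functions $w_0,\ldots,w_M$ on $\R^d$, put
\[
U(t,x):=\sum_{j=0}^M(-R)^{-j}\theta^{(j)}(t/R)w_j(x),\qquad V(t,x):=e^{-i\omega t}\zeta(x/R)U(t,x).
\]
Let $z_0:=1+i\omega$ and $g_j:=(\Delta+z_0)w_j+w_{j-1}$, where $w_{-1}:=0$. The sum telescopes under $\partial_t-\Delta-z_0$, and we obtain
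\begin{equation}\label{eq:PV}
\begin{aligned}
e^{i\omega t}PV={}&\zeta(x/R)\Big(\frac{(-1)^M}{R^{M+1}}\theta^{(M+1)}(t/R)w_M-\sum_{j=0}^M(-R)^{-j}\theta^{(j)}(t/R)g_j\Big)\\
&-2R^{-1}(\nabla\zeta)(x/R)\cdot\nabla U-R^{-2}(\Delta\zeta)(x/R)U.
\end{aligned}
\end{equation}
We will estimate $V$ and $PV$ term by term, using only that each derivative of $\theta$ is bounded. A time derivative then improves the bound by a factor $O(\omega+R^{-1})$. We will have $\omega\lesssim R^{-1/2}$, so this takes care of (c) and of all time derivatives in (b) and (d).

\emph{The case $p>2$.} Let $\omega:=0$, $M:=d$ and $\Phi(x):=\int_{S^{d-1}}e^{ix\cdot\xi}\,d\sigma(\xi)$. Then $(\Delta+z)\Phi(\sqrt z\,x)=0$ for $z>0$. Let $w_j(x)$ be the $j$th Taylor coefficient of $z\mapsto\Phi(\sqrt z\,x)$ at $z=1$. Comparing coefficients shows that $g_j=0$ for all $j$.

By stationary phase, each derivative of $\Phi$ is $O((1+|x|)^{-(d-1)/2})$. Since $w_j$ is a linear combination of the functions $x^\gamma\partial^\gamma\Phi$ with $|\gamma|\leq j$, each derivative of $w_j$ is $O((1+|x|)^{j-(d-1)/2})$. Consequently $U$ and its derivatives are $O((1+|x|)^{-(d-1)/2})$ for $|x|\leq R$. This majorant is bounded, and it belongs to $L^p$ because $\delta>0$. This proves (b).

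The terms in the second line of \eqref{eq:PV} vanish unless $R/2\leq|x|\leq R$. Since $M\geq\frac{d-1}2$, we get $|PV|\lesssim R^{-(d+1)/2}\mathbf 1_{\{|x|\leq R\}}$. Hence
\[
\|PV(t)\|_p\lesssim R^{\frac dp-\frac{d+1}2}=R^{-1-\delta},
\]
which gives (d). Finally, $V(t,x)=\Phi(x)$ for $|t|\leq R$ and $|x|\leq1$, which gives (a).

\emph{The case $p<2$.} Choose $\varepsilon\in(0,\frac12]$ with $(1-\varepsilon)(1+\delta)\geq1+\kappa$ and an integer $M\geq\kappa/\varepsilon$. Put $\rho:=R^{1-\varepsilon}$ and $\omega:=2/\rho$. Let $\Psi(r):=r^{1-d/2}H^{(1)}_{d/2-1}(r)$, where $H^{(1)}_\nu$ is the Hankel function. Then $(\Delta+z)\Psi(\sqrt z|x|)=0$ for $x\neq0$ and $\Real z>0$. By \cite[Section 7.2]{Watson}, there is a $c_d\neq0$ such that for each $l\geq0$,
\begin{equation}\label{eq:hankel}
\Psi^{(l)}(r)=c_d\,i^lr^{-\frac{d-1}2}e^{ir}\big(1+O(|r|^{-1})\big)\qquad(|r|\geq\tfrac14,\ |\arg r|\leq\tfrac\pi4).
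\end{equation}
Put $W_z(x):=\rho^{-1-\delta}(1-\zeta(x))\Psi(\sqrt z|x|)$, and let $w_j$ be the $j$th Taylor coefficient of $z\mapsto W_z$ at $z_0$. Then $g_j$ is the $j$th Taylor coefficient of $(\Delta+z)W_z$, which is supported in $\{|x|\leq1\}$.

For $|z-z_0|\leq1/\rho$ and large $R$ we have $\frac1{4\rho}\leq\Imag\sqrt z\leq\frac2\rho$. So \eqref{eq:hankel} and Cauchy's estimates give
\[
|\partial^\gamma w_j|\leq C_\gamma\rho^j\Gamma,\qquad|g_j|\lesssim\rho^{j-1-\delta}\mathbf 1_{\{|x|\leq1\}},
\]
where $\Gamma(x):=\rho^{-1-\delta}(1+|x|)^{-(d-1)/2}e^{-|x|/(4\rho)}$. Since $\frac dp-\frac{d-1}2=1+\delta$, we have $\|\Gamma\|_p\lesssim1$. Also $\Gamma\leq1$ and $\rho\leq R$, so (b) follows. From \eqref{eq:PV},
\[
\|PV(t)\|_p\lesssim R^{-1}(\rho/R)^M+\rho^{-1-\delta}+R^de^{-R/(8\rho)}\lesssim R^{-1-\kappa},
\]
which gives (d). Finally, let $|t|\leq R$ and $\rho\leq|x|\leq2\rho$. For large $R$ we then have $V=e^{-i\omega t}W_{z_0}$, and \eqref{eq:hankel} shows that $|V|\gtrsim\rho^{-d/p}$ and $|\nabla V|\gtrsim\rho^{-d/p}$. This proves (a).
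\end{proof}

\subsection{Gluing the waves}

\begin{proposition}\label{prop:cascade}
Let $\kappa$ satisfy \eqref{eq:kappa}. Let $s\in[0,1]$, with $s=0$ if $p\in\{1,\infty\}$, and put $a:=\frac{2+2\kappa}{2-s}$. For some $L$ there is a smooth real-valued solution $u$ of \eqref{eq:heats} on $[0,\infty)$ with $u(0)\neq0$ and the following properties.
\begin{enumerate}[$(1)$]
\item If $a<2$, then $\|u(t)\|_p\leq\exp(-ct^{2/(2-a)})$ for some $c>0$ and all large $t$.
\item If $a=2$, then $\|u(t)\|_p\leq\exp(-e^t)$ for all large $t$.
\item If $a>2$, then $u$ has compact support in $[0,\infty)\times\R^d$, and the support can be placed in any neighbourhood of the origin. If in addition $s=0$, then $u$ solves \eqref{eq:G} for a Lipschitz map $G:[0,\infty)\to X_p$ with $G(0)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Note that $a>1$. Let $n_0$ be a large integer. Implicit constants in Steps 1 and 2 do not depend on $n_0$. For $n\geq n_0$ put
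\[
\lambda_n:=n^a,\qquad\ell_n:=n/\lambda_n=n^{1-a},\qquad r_n:=n/\lambda_n^{1/2}=n^{1-a/2}.
\]
Let $t_{n_0}:=0$, $t_{n+1}:=t_n+\ell_n$, $I_n:=[t_n,t_{n+1}]$ and $T_*:=\lim_nt_n\in(0,\infty]$. Let $\varphi$ be the continuous function on $[0,T_*)$ with $\varphi(0)=0$ and slope $\lambda_n$ on $I_n$. Then $\varphi(t_{n+1})-\varphi(t_n)=n$. Put $x_n:=20j_nr_n\mathbf e_1$, where $j_n\in\{0,\ldots,4\}$ is the residue of $n$ modulo $5$. With $V_n$ from Lemma \ref{lem:block}, define
\[
u_n(t,x):=e^{-\varphi(t_n)-\lambda_n(t-t_n)}\lambda_n^{\frac d{2p}}\,V_n\big(\lambda_n(t-t_n),\lambda_n^{1/2}(x-x_n)\big),
\]
and let $u:=\sum_{n\geq n_0}u_n$ for $t\geq0$.

The function $u_n$ is supported where $|t-t_n|\leq2\ell_n$ and $|x-x_n|\leq4r_n$. The sequence $\ell_n$ decreases, and $\ell_n\leq\ell_{n+1}+\ell_{n+2}$ if $n_0$ is large. Hence only the $u_m$ with $|m-n|\leq2$ can be nonzero on $I_n$. These functions have disjoint supports in $x$. Indeed, for $0<|m-m'|\leq4$ and large $n_0$ we have $|r_m-r_{m'}|\leq r_m/10$, so that $|x_m-x_{m'}|\geq12r_m>4r_m+4r_{m'}$.

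\emph{Step 2: estimates.} Let $t\in I_n$ and $|m-n|\leq2$. Then $|t-t_m|\lesssim n^{1-a}$, and between $t_m$ and $t$ the slope of $\varphi$ differs from $\lambda_m$ by $O(n^{a-1})$. Therefore
\[
e^{-\varphi(t_m)-\lambda_m(t-t_m)}\eqsim e^{-\varphi(t)}.
\]
By the disjointness of the supports and Lemma \ref{lem:block}(a),(b),
\begin{equation}\label{eq:size}
\|u(t)\|_p\eqsim e^{-\varphi(t)},\quad\|\nabla u(t)\|_p\gtrsim\lambda_n^{1/2}e^{-\varphi(t)},\quad\|u(t)\|_{W^{2,p}}\lesssim\lambda_ne^{-\varphi(t)}.
\end{equation}
It follows that $\|u(t)\|_{H^{s,p}}\gtrsim\lambda_n^{s/2}e^{-\varphi(t)}$. For $s=0$ this is the first estimate in \eqref{eq:size}. For $s>0$ it follows from the other two and the interpolation inequality $\|\nabla u\|_p\lesssim\|u\|_{H^{s,p}}^{1-\vartheta}\|u\|_{W^{2,p}}^\vartheta$, where $(1-\vartheta)s+2\vartheta=1$.

Put $f:=\partial_tu-\Delta u$. The function $(\partial_t-\Delta)u_m$ is given by the formula for $u_m$ with $V_m$ replaced by $\lambda_mPV_m$. By the choice of $a$ we have $\lambda_nn^{-1-\kappa}=\lambda_n^{s/2}$. So Lemma \ref{lem:block}(d) gives
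\begin{equation}\label{eq:f}
\|f(t)\|_p+\lambda_n^{-1}\|\partial_tf(t)\|_p\lesssim\lambda_n^{s/2}e^{-\varphi(t)}.
\end{equation}
Thus \eqref{eq:heats} holds on $[0,T_*)$. Moreover, Lemma \ref{lem:block}(c) and $|\lambda_m-\lambda_n|\lesssim\lambda_n/n$ yield
\begin{equation}\label{eq:derivative}
\|\partial_tu(t)+\lambda_nu(t)\|_p\lesssim n^{-1/2}\lambda_n\|u(t)\|_p.
\end{equation}

\emph{Step 3: behaviour as $t\to T_*$.} We have $\varphi(t_n)\geq n^2/4$ for large $n$. Also $t_{n+1}\lesssim n^{2-a}$ if $a<2$, and $t_{n+1}\leq\log n$ if $a=2$. In both cases $T_*=\infty$, and (1) and (2) follow from \eqref{eq:size}.

Let $a>2$, so that $T_*<\infty$. By Lemma \ref{lem:block}(b), each derivative of $u_n$ is bounded by a fixed power of $n$ times $e^{-\varphi(t_n)+2n}$. So the series for $u$ converges uniformly together with all its derivatives. Hence $u$ is smooth on $[0,\infty)\times\R^d$. It is supported where $t\leq T_*$ and $|x|\leq84r_{n_0}$, and both bounds tend to zero as $n_0\to\infty$.

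Finally, let $a>2$ and $s=0$. The function $y(t):=\|u(t)\|_p$ is Lipschitz. For $t$ in the interior of $I_n$ and $h\downarrow0$,
\[
y(t+h)\leq(1-h\lambda_n)y(t)+h\|\partial_tu(t)+\lambda_nu(t)\|_p+o(h).
\]
If $n_0$ is large, then \eqref{eq:derivative} gives $y'\leq-\frac12\lambda_ny$ almost everywhere on $I_n$. So $y$ is a decreasing bijection from $[0,T_*]$ onto $[0,y(0)]$. By \eqref{eq:size} and \eqref{eq:f}, $\|\partial_tf\|_p\lesssim-y'$ almost everywhere. Hence
\[
\|f(t)-f(t')\|_p\lesssim|y(t)-y(t')|\qquad(t,t'\in[0,T_*]).
\]
Define $G(y(t)):=f(t)$ for $t\in[0,T_*]$ and $G(r):=f(0)$ for $r>y(0)$. Then $G$ is Lipschitz, $G(0)=0$, and \eqref{eq:G} holds.
\end{proof}

\section{Sharp results for the heat operator}\label{sec:heat}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (1) says that $\delta(p)\leq1$. In that case Proposition \ref{prop:laplacian}(1) and Corollary \ref{cor:power}, with $\alpha=0$, give (2). The difference of two mild solutions of $\partial_tu=\Delta u+F(u)$ solves \eqref{eq:heat}, so (2) implies (3).

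If $\delta(p)>1$, apply Proposition \ref{prop:cascade}(3) with $s=0$ and $1<\kappa<\delta(p)$. This gives the final statement of the theorem. For the Lipschitz map $F(v):=G(\|v\|_p)$, the initial values $u(0)$ and $0$ lead to solutions that agree for large $t$. So (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
If $\delta(p)+s>1$, choose $\kappa$ with $1-s<\kappa<\delta(p)$. Then $a>2$ in Proposition \ref{prop:cascade}, and backward uniqueness fails.

Now let $\delta(p)+s\leq1$, and recall that $\alpha=s/2$. If $s\leq\frac{d+3}{2d+2}$, then the exponent in Proposition \ref{prop:laplacian}(1) satisfies $\kappa+s\leq1$, and Corollary \ref{cor:power} applies. For $d=1$ this covers all $s$. If $d=2$ and $p\notin[\frac43,4]$, use Proposition \ref{prop:laplacian}(3) instead. If $d=2$ and $p\in[\frac43,4]$, then Proposition \ref{prop:laplacian}(2) gives $b_n\lesssim n(1+\log n)^{1/2}$. So \eqref{eq:osgood} holds and Theorem \ref{thm:abstract} applies.
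\end{proof}

The two halves of the argument also match quantitatively.

\begin{theorem}\label{thm:decay}
Let $d\geq2$ and $\frac{2d+2}{d-1}\leq p\leq\infty$, and suppose that $\delta(p)\leq1$. For $C>0$ put
\[
\Lambda_C(t):=
\begin{cases}
\exp\big(-Ct^{2/(1-\delta(p))}\big)&\text{if }\delta(p)<1,\\
\exp(-e^{Ct})&\text{if }\delta(p)=1.
\end{cases}
\]
Each solution of \eqref{eq:heat} on $[0,\infty)$ with $u(0)\neq0$ satisfies $\|u(t)\|_p\geq\Lambda_C(t)$ for some $C$ and all $t\geq1$. Conversely, for some $L,c>0$ there is such a solution with $\|u(t)\|_p\leq\Lambda_c(t)$ for all large $t$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:laplacian}(1) applies with $\kappa=\delta(p)$, so the lower bound follows from Corollary \ref{cor:power}. For the upper bound use Proposition \ref{prop:cascade} with $s=0$ and $\kappa=\delta(p)$, which is allowed since $p>2$.
\end{proof}

\begin{remark}\label{rem:sharp}
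For $Y=X$, the condition $\kappa\leq1$ in Corollary \ref{cor:power} cannot be relaxed, even on uniformly convex spaces. Given $\kappa>1$, choose $d$ and $p\in(2,\infty)$ with $\delta(p)=\kappa$. Then $-\Delta$ has resolvent growth $CR^\kappa$ on $L^p(\R^d)$, and backward uniqueness fails by Theorem \ref{thm:main}.
\end{remark}

\begin{problem}\label{prob}
Let $d\geq3$ and $\frac{d+3}{2d+2}<s\leq1$. Does \eqref{eq:condition} imply backward uniqueness for \eqref{eq:heats}?
\end{problem}

For $s=1$, the proof of Proposition \ref{prop:laplacian} and Theorem \ref{thm:abstract} show that it would suffice to have $\|T_{g,R}\|_{p\to p}\lesssim(\log R)^{1/2}$ for $p=\frac{2d}{d-1}$. This is a logarithmic form of the Bochner--Riesz estimate at the critical exponent.

\end{document}
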